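# Kosterlitz–Thouless scaling for the survival time of oriented percolation with temporal disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study oriented percolation in $1+1$ dimensions in a randomly changing environment. Each time layer is bad with probability $\delta$, sites of bad layers are open with probability $p$, and all other sites are open. The rate at which the survival time diverges as $p\uparrow p_c$ has been disputed for such models. In 1996, Jensen reported power laws with disorder-dependent exponents. In 2015, Vojta and Hoyos predicted instead an essential singularity $\exp(C(p_c-p)^{-1/2})$.

We prove that the singularity is essential when $\delta$ is small, and that the exponent tends to the predicted value $1/2$ as $\delta\to0$, with matching upper and lower bounds.

## 1. Introduction

This paper determines how long a slightly subcritical infection survives when the whole population shares one fluctuating environment.

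We use the model of Kesten, Sidoravicius and Vares [11]. Its sites are the pairs $(x,t)$ with $t\in\mathbb Z_{\ge0}$ and $x\in\mathbb Z+t/2$. The sites with a given $t$ form a *layer*. The rules are as follows.

- Layers are independently *bad* with probability $\delta$, and *good* otherwise.
- Given the layers, sites are independently open, with probability $p$ in bad layers and $q$ in good layers.
- The origin is infected. An infected open site $(x,t)$ infects $(x\pm\frac12,t+1)$.

Let $\Theta_t(p)$ be the probability that some site is infected at time $t$, and let $\Theta=\lim_t\Theta_t$. The basic rigorous result is the existence of a surviving phase.

**Theorem 1.1** ([11]). *If $q$ exceeds the critical value of homogeneous oriented site percolation and $p>0$, then $\Theta>0$ for all sufficiently small $\delta$.*

Hilário, Sá, Sanchis and Teixeira [8] gave a simpler multiscale approach, and Leproult and Vares [14] recently studied the case of critical bad layers. These works concern whether percolation occurs. We know of no rigorous result on the near-critical time scale.

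In the physics literature, Kinzel [12] argued that temporal disorder changes the universality class. Jensen [9, 10] found power laws with nonuniversal exponents, and a power-law ansatz is also used in the recent numerical study [15]. Vojta and Hoyos [16] predicted a transition of Kosterlitz–Thouless type, in which the logarithm of the correlation time diverges with exponent $1/2$. Simulations supporting this appear in [1]. Their renormalization argument neglects spatial fluctuations, and they leave open whether it describes only a transient regime.

From now on we take $q=1$. Define the critical point and the median survival time by
$$p_c=\inf\{p:\Theta(p)>0\},\qquad \xi(p)=\min\{t:\Theta_t(p)\le 1/2\}.$$

**Theorem 1.2.** *For every $\eta>0$ there is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. We have $0<p_c<1$, and for all sufficiently small $\varepsilon>0$,*
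$$\exp\big(\varepsilon^{-1/2+\eta}\big)\le \xi(p_c-\varepsilon)\le \exp\big(\varepsilon^{-1/2-\eta}\big).$$

**Remark 1.3.** The theorem excludes every power law. For fixed $\delta$, however, it locates the exponent only within $\eta$ of $1/2$. We do not treat $q<1$, weak disorder or higher dimensions. Nor do we confirm the other predictions of [16]: the lower bound forces $\Theta_t(p_c)\ge1/2$ for all $t$, whereas they predict logarithmic decay.

Section 2 contains preliminaries, and Section 3 analyzes chunks of bad layers. The upper and lower bounds are proved in Sections 4 and 5. Two geometric lemmas are proved in Appendix A.

### 1.1. High-level proof sketch

Our starting point is an idea of Lam, Nguyen and Yang [13] for the SIRS process on a star, where the root is a common environment for all leaves. They group consecutive bad rounds into *chunks* separated by good rounds. The losses multiply along a chunk, so a negative moment of the surviving fraction can be summed geometrically.

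We apply this idea at every scale. Say that a stretch of layers has strength $W$ if its crossings are about $W$ sites apart. Two stretches at distance $t$ act as one of strength $W_1W_2/t$. This rule also underlies [11] and [16]. Weight each chunk by its strength. At time scale $e^\ell$, the weighted distribution of $u=\log W-\ell$ then approximately follows the equation of Derrida and Retaux [6],
$$\partial_\ell F=\partial_uF+\tfrac12F*F .$$
Its criticality condition $\int u\,dF=1$ goes back to Collet, Eckmann, Glaser and Martin [5]. Perturbations of a critical solution grow like $\ell^2$, which is the mechanism behind the exponent $1/2$ proved for the discrete recursion by Chen et al. [4]. A change $\varepsilon$ in $p$ should therefore become visible when $\varepsilon\ell^2\approx1$.

There are two obstacles. First, the errors in the equation are much larger than $\varepsilon$. We therefore follow the difference between two coupled percolations, with errors proportional to that difference. Second, a chunk contains exponentially many apparently harmless bad layers, all of which feel the change in $p$. We bound their total influence with a correlation inequality of the kind conjectured by Konno and proved by van den Berg, Häggström and Kahn [2].

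## 2. Preliminaries

### 2.1. Notations

- Given $\eta$, we fix a small $\theta>0$ with $1/\theta$ an integer, and then take $\delta$ small. By Theorem 1.1, $p_c\to0$ as $\delta\to0$.
- The constants $c,C$ are absolute, while $K$ may depend on $\theta$. They may change from line to line.
- The symbol $o(1)$ denotes a quantity that tends to $0$ as $\delta\to0$, uniformly in all levels and in $p\in[p_c/2,2p_c]$.

### 2.2. Words and crossings

A *word* $w$ is a finite sequence of $|w|$ layers, and a *factor* is a consecutive part of it. A *crossing* is a sequence $x_0,\dots,x_{|w|}$ with steps $\pm\frac12$ such that $x_s$ is open in layer $s$ for $s<|w|$. It *joins* $x_0$ to $x_{|w|}$. Two crossings that change order must meet, and the pointwise minimum and maximum of two crossings are crossings.

For a fixed word, we write

- $\phi_w(R)$ for the probability that a crossing starts in a given interval of $R$ sites;
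- $\rho^+(w)$ and $\rho^-(w)$ for the probability that a given site starts, respectively ends, a crossing;
- $m(w)$ for the expected number of sites joined to a given starting site.

By Harris' inequality, $1-\phi_w$ is supermultiplicative. Crossings that start more than $|w|$ apart use disjoint sites. Hence $\sigma(w)=\lim_R-\frac1R\log(1-\phi_w(R))$ exists, and
$$1-e^{-\sigma(w)R}\le\phi_w(R)\le\sigma(w)(R+|w|).\tag{2.1}$$
The same bounds, with the same $\sigma$, hold for crossings that end in a given interval.

The *strength* of $w$ is $W(w)=\max\{1/\sigma(w),|w|\}$. It is at least the strength of any factor. By (2.1),
$$1-e^{-R/W}\le\phi_w(R)\le (R+|w|)/W,\qquad 1/\sigma(w)\ge R/\phi_w(R)-R.\tag{2.2}$$

For $w=b_1G_1b_2\cdots b_r$, divide the starting sites of each $b_i$ into cells of $R$ sites. A union bound over the cells visited gives
$$\phi_w(R)\le\Phi(R):=\prod_{i=1}^r\frac{R+|b_i|}{W(b_i)}\ \prod_{i=1}^{r-1}\Big(2+\frac{|b_i|+|G_i|+|b_{i+1}|}{R}\Big).\tag{2.3}$$
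Each term of the first product may be replaced by $\phi_{b_i}(R)$.

### 2.3. Chunks of bad layers

Put $T_0=1$ and
$$\ell_k=\log(T_k/p),\qquad N_k=\lceil\log^{20}\ell_k\rceil,\qquad \tau_k=\log N_k,\qquad T_{k+1}=N_kT_k.$$
We omit the index $k$ when the level is clear.

At each level we cut the environment into i.i.d. words called *letters*. A letter is good or bad, and a bad letter has a distinguished factor, its *core*. The level-$0$ letters are the layers, and a bad layer is its own core. To form a level-$(k+1)$ letter, read level-$k$ letters as follows, where $g$ stands for any good letter.

- If the next $N$ letters are good, they form a good letter.
- Otherwise, read until a bad letter has been followed by $2N$ good ones. The result is a *chunk* $g^{j_0}a_1g^{j_1}a_2\cdots a_rg^{2N}$, with bad letters $a_i$, $j_0<N$ and $j_i<2N$. Its core runs from the start of the core of $a_1$ to the end of the core of $a_r$.
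- A chunk is a good letter if $r=1$ and its core has strength at most $N^{1/10}T$. We then say that the core is *absorbed*. All other chunks are bad letters.

Letters retain their decomposition into letters of lower levels. For a core $b$ at level $k$, put
$$X=W(b)/T,\qquad u=\max\{\log X,0\},\qquad Z=|b|/T.$$
Let $\mathbb E_k$ denote expectation over a level-$k$ letter, restricted to the event that it is bad, and let $\pi_k=\mathbb E_k[1]$. Level $k$ is *sparse* if $\sum_{i\le k}N_i\pi_i\le\ell_0^{-1/4}$.

The following facts hold by induction. Every letter has length at least $T_k$, and every core has $X\ge1/N$. Every level-$(k+1)$ letter ends with $N_k$ good level-$k$ letters. A bad level-$k$ letter has the form $H'bH$, where
$$H'=g_{k-1}^{j_{k-1}}\cdots g_0^{j_0}\quad(j_i<N_i),\qquad H=g_0^{2N_0}\cdots g_{k-1}^{2N_{k-1}},$$
and $g_i$ stands for a good level-$i$ letter. All combinations occur, so $H'$, $b$ and $H$ are independent.

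Consecutive cores in a chunk are separated by a *gap* $G=Hg^jH'$. We write $\Gamma=|G|/T$. Given $j$, a gap determines its decomposition, and summing over the possible $H'$ gives, at a sparse level,
$$\mathbb P(G=w)\le\frac2T\,\mathbb P(\text{the environment begins with }w).\tag{2.4}$$

Let $n_i=\lfloor\ell_i^2\rfloor$. A word $G$ is *clear from the left* at level $k$ if it has prefixes $G_0\subseteq\dots\subseteq G_k=G$ with two properties:

- $G_i$ is a factor of a string of at most $n_i$ good level-$i$ letters;
- for $i<k$, $G_i$ contains $N_i$ consecutive letters of that string.

*Clear from the right* is defined in the same way with suffixes.

Completing with good layers, one sees inductively that $H'$ is a prefix of a good level-$k$ letter. Likewise, for $k\ge1$, $H$ is a suffix of three good level-$k$ letters and contains the last two. Hence $H$, $Hg^N$ and all gaps are clear from the left, with $G_i=g_0^{2N_0}\cdots g_i^{2N_i}$ for $i<k$. Gaps and $g^NH'$ are clear from the right, with $G_i=g_i^{N_i}g_i^{j_i}\cdots g_0^{j_0}$.

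### 2.4. Probabilistic tools

**Lemma 2.1.** *At a sparse level, a good letter satisfies $\mathbb E|g|\le(1+C\ell_0^{-1/4})T$ and $\mathbb Ee^{|g|/T}\le10$. A gap satisfies $\Gamma\ge j$, $\mathbb E\Gamma\le(1+C\ell_0^{-1/4})j+C$ and $\mathbb Ee^\Gamma\le10^{j+5}$.*

*Proof.* We use induction on the level. The bounds for gaps follow from those for good letters by independence and Jensen's inequality.

A Taylor expansion gives $\mathbb Ee^{|g|/(NT)}\le1+(1+o(1))/N$. So for a letter $g^N$, the exponential moment at the next level is at most $e^{1+o(1)}$. A good letter of the next level is a chunk with probability at most $2N\pi_k$, and in that case its exponential moment is at most $C$. This preserves the exponential bound and multiplies the normalized mean by at most $1+CN\pi_k$. ∎

Call a gap *typical* if $j\ge\tau$ and $\Gamma\le(1+\tau_0^{-1/2})j$. For $j\ge\tau$, Markov's inequality shows that this has probability $1-o(1)$.

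The next two lemmas hold for every word of the stated form. Put $\beta_k=2^{-N_k^{1/10}}$, $d_0=1$, and $d_k=T_k/100$ for $k\ge1$.

**Lemma 2.2.** *There are numbers $v_k=1-o(1)$ such that every string of at most $n_k$ good level-$k$ letters has a nondecreasing curve $\gamma$ with the following properties.*

(a) *It increases by at least $v_kjT_k/2-d_k$ over any $j$ consecutive letters. For $k\ge1$, it increases by at least $T_k/3$ over any $N_{k-1}$ consecutive good level-$(k-1)$ letters.*

(b) *For each real $y$, with probability at least $1-\beta_k$ some crossing stays within $d_k$ of $y+\gamma$.*

**Lemma 2.3.** *Let $G$ be clear from the left, let $\gamma_i$ be the curve of $G_i$ normalized by $\gamma_i(0)=0$, and let $z$ be a starting site.*

(a) *With probability $1-o(1)$, for every $i\le k$ and each sign, some crossing of $G_i$ from $z$ stays within $T_i/50$ of $z\pm\gamma_i$.*

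(b) $\rho^+(G)\ge\rho^+(G_i)-2\sum_{i'\ge i}\beta_{i'}$.

(c) *If $w$ is a prefix with $G_{i-1}\subseteq w\subseteq G_i$, then $m(w)\ge cT_i\,\rho^-(w)$.*

*The time-reversed statements hold for words clear from the right. Moreover:*

(d) *Two sites at opposite ends of a gap are joined with probability $1-o(1)$, for each of $D=\lceil v_k(j+1)T\rceil$ consecutive values of their displacement.*

At a sparse level $k$, with probability $1-o(1)$ the first $N_i$ letters of level $i$ are good for every $i\le k$. These prefixes form a clear word, so
$$\Theta_{T_k}(p)=1-o(1)\qquad\text{if level }k\text{ is sparse}.\tag{2.5}$$

Our extinction criterion is a negative-moment bound along a long chunk. A tilde refers to a second parameter $\tilde p$, while letters remain defined by $p$.

**Lemma 2.4.** *There is an absolute constant $C_0$ with the following property. Let $k=0$, or let $k$ be sparse with $\mathbb E_k[X]\le1/2$. Let $\mathcal M$ be a set of cores of length at most $T$, and let $0\le x(b)\le1/\tilde\phi_b(T)$ on $\mathcal M$. Suppose that for some $1\le U\le V$,*
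$$T\le e^V,\qquad x\le e^V,\qquad \mathbb E_k[1_{\mathcal M}]\le e^{-U},\qquad U\,\mathbb E_k[x1_{\mathcal M}]\ge C_0 .$$
*Then $\Theta(\tilde p)=0$ and $\log\xi(\tilde p)\le CV\log(2V)$.*

*Proof.* Write $\pi'=\mathbb E_k[1_{\mathcal M}]$ and $f=\mathbb E_k[x1_{\mathcal M}]$. Read letters until $n$ cores $b_1,\dots,b_n\in\mathcal M$ have appeared, and call the resulting word $w$. Letters have mean length at most $2T$, so $\mathbb E|w|\le2nT/\pi'$.

Let $G_i$ be the word between $b_i$ and $b_{i+1}$. By (2.3), the factor $b_1G_1\cdots b_n$ is crossed from a given cell of $T$ sites with probability at most $1/\Upsilon$, where
$$\Upsilon=\prod_{i\le n} x(b_i)\Big/\prod_{i<n}(4+|G_i|/T)\le e^{nV}.$$
The number $j$ of whole letters in $G_i$ is geometric, and $\mathbb E[1/(j+1)]\ge\pi'\log(1/\pi')\ge\pi'U$. Given these numbers and the cores, $\mathbb E|G_i|\le C(j+1)T$. Jensen's inequality therefore gives
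$$\mathbb E\Upsilon\ge(f/\pi')(cfU)^{n-1}\ge2^{n-1}f/\pi'.$$
With $n=\lceil C\log(2U)\rceil$ we obtain $T\,\mathbb E\Upsilon\ge100\,\mathbb E|w|$.

Let $J$ be the distance from a given site to the nearest starting site of a crossing of $w$ weakly to its left, truncated at $Te^{nV}$. Since $\tilde\phi_w(R)\le(R+2|w|)/(T\Upsilon)$, we have
$$\mathbb EJ\ge T\,\mathbb E\Upsilon/4-2\,\mathbb E|w|\ge23\,\mathbb E|w|.$$

Cut the environment into i.i.d. copies of $w$. The rightmost infected site is bounded above by a random walk with steps $|w|/2-J$, and the leftmost one is bounded below symmetrically. The law of large numbers gives extinction.

After $n'=\lceil100e^{2nV}\rceil$ copies, Chebyshev's inequality shows that each of the two sums of $J$'s exceeds $11n'\,\mathbb E|w|$ with probability at least $0.96$. The elapsed time is at most $20n'\,\mathbb E|w|$ with probability at least $0.95$. On these events the two walks have crossed. Since $1/\pi'\le Ue^V$, the bound on $\xi$ follows. ∎

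At level $0$, with $x=1/\tilde p$ and $U=\log(1/\delta)$, the lemma gives
$$p_c\ge\delta\log(1/\delta)/C_0>0.\tag{2.6}$$

## 3. Weights of chunks: main ideas and useful lemmas

### 3.1. Merging cores

Consider a chunk with $r\ge2$ and core $b=b_1G_1\cdots b_r$. The quantities $X_i,Z_i,\Gamma_i$ refer to its parts, and $\Gamma_r=0$. A core is *regular* if $X\ge e^N$ and $Z\le1$. The chunk is a *regular pair* if $r=2$ and both cores are regular.

Take $R=\lfloor\sqrt{j+1}\rfloor T$ for a regular pair whose gap is $Hg^jH'$, and $R=T$ otherwise. In both cases $R\le|b|$. The slack in (2.3) is measured by
$$\Xi=\max\{1,\,W(b)\Phi(R)/R\}.$$

**Lemma 3.1.** (a) *Every such chunk satisfies*
$$W(b)/T\le\prod_i CN^2X_i(1+\Gamma_i),\qquad \Xi\le\prod_i\big[CN(1+Z_i)(1+\Gamma_i)\big]^3 .$$

(b) *For a regular pair, define $\varrho$ by $W(b)/T=\varrho X_1X_2/(j+1)$. Then $\varrho+\Xi\le C(1+\Gamma/(j+1))^2$. If the gap is typical, then $\varrho=1+o(1)$ and $\Xi=1+o(1)$.*

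*Proof.* Consider a word $wGw'$, where $G$ is a gap. Choose a crossing of $w$ from an interval of $R'$ sites. Then choose a crossing of $w'$ from the $D$ sites supplied by Lemma 2.3(d), and join the two through $G$. The three steps use disjoint layers. By (2.2) and $1/(1-e^{-x})\le1+1/x$,
$$W(wGw')\le(1+o(1))\,(R'+|wGw'|)\Big(1+\frac{W(w)}{R'}\Big)\Big(1+\frac{W(w')}D\Big).\tag{3.1}$$
The same holds with $w$ and $w'$ exchanged.

If both strengths are at least $T/N$, let $w$ be the stronger word and take $R'=\lceil W(w)\rceil$. This gives $W(wGw')\le CN^2(1+\Gamma)W(w)W(w')/T$. Iterating proves the first bound in (a), and the second follows from the definition of $\Phi$.

For a regular pair, $R'=N^2T$ gives $\varrho\le(1+o(1))(1+\Gamma/N^2)$. Also,
$$\frac{\Phi(R)}R\le\frac{(1+T/R)^2\,(2R+(\Gamma+2)T)}{W(b_1)W(b_2)} .$$
These two bounds give the upper bounds in (b). For a typical gap the numerator is $(1+o(1))jT$, and the last inequality of (2.2) gives $\varrho\ge1-o(1)$. ∎

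### 3.2. The flow of weights and marks

A *mark* is a function $z\ge0$ on cores such that every chunk with $r\ge2$ satisfies
$$z(b)\le\Xi^{1/\theta}\big(z(b_1)+\dots+z(b_r)\big)+s(b),$$
where $s\ge0$ is called the *source*. The mark is *exact* if $s=0$ and $z(b)\ge(1-o(1))(z(b_1)+z(b_2))$ for all regular pairs with typical gaps.

Given a scale $h$, define measures on $[0,\infty)$ and norms by
$$F^z_k(\varphi)=2h\,\mathbb E_k[Xz\,\varphi(u/h)],\qquad \|z\|_k=2h\,\mathbb E_k\big[Xz(1+u/h)^de^Z\big].$$
Here $d=2$ for marks. For $z\equiv1$ we take $d=4$ and write $F_k$. Let $\|z\|_k^{\rm long}$ be the part of the norm with $Z>1$. Let $S_k$ be the norm of $s$, restricted to the cores newly formed at level $k$.

We index levels by $t=\ell_k/h$. The notation $a'\le f$ means that $a_{t_2}-a_{t_1}\le\int_{t_1}^{t_2}f\,dt$ for all levels $t_1\le t_2$, up to the stated error.

**Lemma 3.2.** *Fix $K$. Let $k'<k''$ satisfy $\ell_{k'}=h$ and $\ell_{k''}\le Kh$. Suppose that $\sum_{i<k'}N_i\pi_i\le\ell_0^{-1/3}$ and that $\|1\|_k\le K$ for $k'\le k<k''$. Then the following hold on this range.*

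(a) $\sum_kN_k\pi_k\le h^{-1/2}$.

(b) *For $\varphi=1,x,\dots,x^4$, with error $o(1)$,*
$$F(\varphi)'\le-F(\varphi')+\tfrac12(F*F)(\varphi).$$
*Equality holds if $\varphi(0)=0$.*

(c) *For a mark $z$ and $\varphi=1,x,x^2,xe^{-x}$, with error $o(1)\max_k\|z\|_k+C\sum_kS_k$,*
$$F^z(\varphi)'\le-F^z(\varphi')+(F*F^z)(\varphi).$$
*Equality holds if $z$ is exact and $\varphi(0)=0$.*

(d) $\|z\|_k^{\rm long}\le2^{k'-k}\|z\|_{k'}^{\rm long}$ *up to the same error, also for $z\equiv1$.*

*Proof.* We proceed by induction along the range, so that Lemma 2.1 is available. There are at most $Kh$ levels, and $N=h^{o(1)}$. Put $\Delta=\tau/h$.

*New cores.* By Lemma 3.1(a), the value of $X\,\Xi^{1/\theta}(1+u/h)^de^Z$ for a new core is at most
$$\prod_i KX_i(1+u_i/h)^de^{Z_i}\cdot[N(1+\Gamma_i)]^Ke^{\Gamma_i/N}.\tag{3.2}$$
Cores and gaps are independent, and each gap factor has mean $h^{o(1)}$. Summing over the $j_i$, the chunks with $r$ bad letters contribute at most $\|z\|_k\,h^{-(r-1)(1-o(1))}$ to $\|z\|_{k+1}$, apart from the source. If one of the cores is irregular, the corresponding norm in this bound can be restricted to irregular cores.

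*Lone cores.* A core that is alone in its chunk is either absorbed or passes to the next level with $X$ and $Z$ divided by $N$. In the latter case its probability is multiplied by
$$\sum_{j_0<N}(1-\pi)^{j_0+2N}=N(1-O(N\pi))\le N.$$
So its contribution to the norm never increases. That contribution is at least halved at each step after which $Z>1$, which proves (d).

Once $X<e^N$, a lone core is absorbed within $h^{o(1)}$ steps. Hence the irregular parts of the norms, summed over the whole range, are at most $h^{o(1)}(\max\|z\|_k+\sum S_k)$. This proves (a), because $X\ge1/N$ for all cores and $X\ge e^N$ for regular ones. It also shows that all chunks with $r\ge2$ other than regular pairs fit within the stated errors.

*Main terms.* Lone cores with $X\ge N$ move by $-\Delta$. By Taylor's formula they contribute $F^z(\varphi)-\Delta F^z(\varphi')$, with error $O(\Delta^2+N\pi)\|z\|_k$. Extending this formula to the cores with $X<N$ costs $O(\Delta)$ times the irregular part of the norm, together with a loss from absorption. That loss is proportional to $\varphi(0)$ and has the sign required by the inequality.

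Regular pairs contribute
$$2h\sum_{j_0<N}\sum_{j<2N}(1-\pi)^{j_0+j+2N}\;\mathbb E\Big[\frac{\varrho X_1X_2}{(j+1)N}\,z(b)\,\varphi(u(b)/h)\Big].$$
Here the cores are integrated against $\mathbb E_k\otimes\mathbb E_k$, restricted to regular cores, and the gap against its law. For a typical gap, $\varrho$ and $\Xi$ are $1+o(1)$, and $u(b)=u_1+u_2+O(\tau)$.

The sum of $1/(j+1)$ over $\tau\le j<2N$ is $(1+o(1))\tau$, and the sum over $j<\tau$ is $o(\tau)$. By Lemma 3.1(b), atypical gaps are negligible, since $\Gamma/(j+1)$ has a bounded exponential moment.

Thus, apart from the source, regular pairs contribute at most $\Delta(F*F^z)(\varphi)+o(\Delta)\|z\|_k$, with equality for an exact mark. For $z\equiv1$ they contribute $\frac\Delta2(F*F)(\varphi)+o(\Delta)$. Restoring the irregular cores in these convolutions is again within the errors. Summing over the levels completes the proof. ∎

### 3.3. Leaving the critical window

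From now on, a norm is taken on the scale $h=\ell_k$ of its own level unless another scale is specified. Let $A_k=2\,\mathbb E_k[Xu]$, and let $k^\circ$ be the first level with $|A_k-1|>\theta$.

**Proposition 3.3.** *Let $p_c/2\le p<p_c$. Then $k^\circ<\infty$, and there is a level $k^*\ge k^\circ$ with $\ell_{k^*}\le K\ell_{k^\circ}$ such that:*

(a) *all levels $k\le k^*+2$ are sparse and satisfy $\|1\|_k\le K$;*

(b) *for $i\le k\le k^*+2$,*
$$\Big|\sum_{i\le j<k}\tau_j\mathbb E_j[X]-\log(\ell_k/\ell_i)\Big|\le C\theta\log(\ell_k/\ell_i)+K;$$

(c) *for some $1\le U\le V=K\ell_{k^*}$, we have $U\,\mathbb E_{k^*}[X;\,U\le u\le V,\ Z\le1]\ge16C_0$.*

*Proof.* Write $a_i=F(x^i)$, so that $a_1=A$, and put $P=\exp\int_1^ta_0$. Lemma 3.2 gives
$$\begin{gathered}a_0'\le\tfrac12a_0^2,\qquad (A-1)'=a_0(A-1),\qquad a_2'=a_0a_2+A^2-2A,\\ a_3'=a_0a_3+3a_2(A-1),\qquad a_4'=a_0a_4+4a_3(A-1)+3a_2^2.\end{gathered}$$
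Changing the scale from $h$ to $th$ multiplies $a_i$ by $t^{1-i}$.

In each step below, we apply the lemma up to the first level at which $\|1\|$ exceeds a large constant, and the estimates show that this level is not reached. The scales grow geometrically, so Lemma 3.2(a) keeps all levels sparse. By (2.6), $A_0\le4C_0$.

*Step 1: inside the window.* We construct *checkpoints*, which are levels before $k^\circ$ where
$$a_0\le100,\qquad a_4\le5a_3,\qquad \|1\|^{\rm long}\le1.$$
If $k^\circ>0$, level $0$ is the first checkpoint. Hölder's inequality gives
$$A^3\le a_0^2a_3,\qquad a_2^2\le Aa_3,\qquad a_3^3\le Aa_4^2.$$
In particular $10^{-4}/2\le a_3\le26$ at a checkpoint.

Start from a checkpoint. For $t\le2$, and up to level $k^\circ$, the equations give
$$a_3(t)=(1+O(\theta))\,P\,a_3(1),\qquad a_4(t)/a_3(t)\le5+3(t-1)+O(\theta).$$
Thus $a_3\le100$, and hence $P\le3\cdot10^6$ and $a_0\le101\sqrt P$. So the norm stays below an absolute constant.

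If $k^\circ$ is not reached by $t=2$, then $\int_1^2a_0\le15$ provides a level $t\in[3/2,2]$ with $a_0\le31$. On its own scale, this level is the next checkpoint. Its third moment is $(1+O(\theta))Pa_3(1)/t^2$. Since $a_3$ is bounded above and below at checkpoints, multiplying these relations proves (b) up to $k^\circ$.

If $k^\circ=\infty$, all levels are sparse, and (2.5) contradicts $p<p_c$.

*Step 2: the exit is not downward.* Suppose that at some level $A\le1-\theta$, $a_0+a_4\le K_1$ and $\|1\|^{\rm long}\le2$, where $K_1$ is large in terms of $\theta$.

We have $1-A=P(1-A(1))+o(1)$ and $A\ge0$, so $P\le2/\theta$. It follows that $a_0,a_2\le K$ and $a_4\le Kt$ on $[1,K_2]$, where $K$ does not depend on $K_2$. While $A\ge1/2$, we have $a_0\ge A^2/a_2\ge1/(4K)$. So for large $K_2$, $A\le1/2+o(1)$ on $[K_2/2,K_2]$.

Some level in this interval has $ta_0\le3\log(2/\theta)$. On its own scale it satisfies the initial conditions again. Iterating, all levels are sparse, which contradicts $p<p_c$. Therefore $A_{k^\circ}>1+\theta$.

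*Step 3: the upward exit.* Take $h=\ell_{k^\circ}$. The equations give
$$\theta P/2\le A\le CP,\qquad a_0\le C\sqrt P,\qquad a_2\le CP^2t,$$
and they bound $a_3$ and $a_4$ in terms of $P$ and $t$. Hence $a_0\ge A^2/a_2\ge c\theta^2/t$, so that $t\le P^{C/\theta^2}$. Let $k^*$ be the first level with $P\ge K_3$, for a large $K_3$. Then (a) and (b) hold.

At level $k^*$, let $\hat F$ be the part of $F$ with $Z\le1$ and $1/a_0\le x\le a_2$. The discarded part contributes at most $5$ to $A$, so
$$\theta K_3/2-5\le\hat F(x)\le\big(1+\log(a_0a_2)\big)\sup_{x\ge1/a_0}x\hat F[x,\infty).$$
The logarithm is at most $C\theta^{-2}\log K_3$. Taking $K_3$ large proves (c). ∎

### 3.4. Growth of marks

**Proposition 3.4.** *In the setting of Proposition 3.3, the following hold.*

(a) *For every mark and every $k\le k^*$,*
$$\|z\|_k\le K\ell_k^{2+C\sqrt\theta}\|z\|_0+K\sum_{j\le k}(\ell_k/\ell_j)^{2+C\sqrt\theta}S_j .$$

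(b) *Let $i<k$ be checkpoints, and let $z$ be an exact mark started from $z\equiv1$ at level $i$. Then*
$$\ell_k\,\mathbb E_k[Xz;\ c\ell_k\le u\le C\ell_k,\ Z\le1]\ge K^{-1}(\ell_k/\ell_i)^{2-C\theta}.$$

*Proof.* Write $z_i=F^z(x^i)$. Lemma 3.2(c) gives
$$z_0'\le a_0z_0,\qquad z_1'\le a_0z_1+(A-1)z_0,\qquad z_2'\le a_0z_2+2(A-1)z_1+a_2z_0.$$
By Gronwall's inequality, on any range used above, the norm is bounded by a constant times the sum of its initial value and the sources.

Consider the range between consecutive checkpoints, where this constant is absolute. Put $\mathcal E=\theta\|z\|+\sum S_j$, with the norm taken at the start of the range. Then $z_1(t)\le Pz_1(1)+C\mathcal E$. For an exact mark, also $z_1(t)\ge Pz_1(1)-C\mathcal E$.

To control $z_0$, use $\varphi=xe^{-x}$:
$$F^z(\varphi)'\le\big(1+F(e^{-x})\big)F^z(\varphi)-\big(1-F(\varphi)\big)F^z(e^{-x}).$$
We have $1-F(\varphi)\ge c$, because $|A-1|\le\theta$ and $a_0\le C$. Since $0\le F^z(\varphi)\le z_1$, it follows that $\int F^z(e^{-x})\,dt\le Cz_1(1)+C\mathcal E$. As $e^{-x}+x\ge1$, the same bound holds for $\int z_0\,dt$. Hence, at the end of the range,
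$$z_0\le Cz_1(1)+C\mathcal E,\qquad z_2\le Pz_2(1)+Cz_1(1)+C\mathcal E.$$

Let $\mathcal B=z_0+z_2+\|z\|^{\rm long}$, which is comparable to $\|z\|$. After rescaling by $t\in[3/2,2]$,
$$z_1^{\rm new}\le Pz_1+C\mathcal E,\qquad \mathcal B^{\rm new}\le\tfrac23P\mathcal B+Cz_1+C\mathcal E .$$
So, apart from sources, $z_1+\sqrt\theta\,\mathcal B$ grows by a factor at most $(1+C\sqrt\theta)P$. Since $\log P=2\sum\tau_j\mathbb E_j[X]$ over the range, Proposition 3.3(b) gives (a).

For an exact mark, the same inequalities preserve $\mathcal B\le C_1z_1$ for a large absolute constant $C_1$. Thus $z_1$ grows by a factor at least $(1-C\theta)P$. The bound on $\mathcal B$ and Lemma 3.2(d) show that at least half of $z_1$ comes from cores with $c\le x\le C$ and $Z\le1$. This gives (b). ∎

## 4. Proof of the upper bound in Theorem 1.2

### 4.1. General strategy

Define the letters using $p=p_c-\varepsilon/2$, and couple this percolation monotonically with the one at $p^-=p_c-\varepsilon$. A superscript $-$ refers to $p^-$. Put
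$$L=\varepsilon^{-1/2-\eta/2},\qquad Y(b)=\sigma(b)/\sigma^-(b)-1.$$
We show that $Y$ dominates $\varepsilon$ times an exact mark. At scale $L$, the cores are then strong enough at $p^-$ for Lemma 2.4 to apply.

**Lemma 4.1.** *Let $\varepsilon$ be small, and consider a level with $\ell_k\ge L^\theta$. Every regular core has $Y\ge\varepsilon$. For a regular pair with a typical gap,*
$$Y(b)\ge(1-o(1))\big(Y(b_1)+Y(b_2)\big).$$

*Proof.* Let $R=\lceil e^{N/2}\rceil T$, and let $w$ be a regular core or the core $b$ of such a pair. By (2.1), at both parameters and for $R\le R'\le9R$,
$$\phi_w(R')=\sigma(w)R'\big(1+O(e^{-N/3})\big).\tag{4.1}$$
At these levels, $e^{-N/3}/\varepsilon$ is negligible.

For an increasing event $E$ depending on finitely many sites and $\lambda\ge1$, one has $\mathbb P_{p^\lambda}(E)\le\mathbb P_p(E)^\lambda$ [7, Theorem 2.38]. Here $p^-=p^\lambda$ with $\lambda\ge1+\varepsilon/2$, and $\phi_w(R)\le e^{-N/3}$. So (4.1) gives $\sigma^-(w)\le(1-\varepsilon)\sigma(w)$, which proves the first claim.

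Call an interval $I$ of $R$ sites *fragile* for $w$ if it starts a $p$-crossing but no $p^-$-crossing. By (4.1), this has probability $(1+o(1))R(\sigma-\sigma^-)(w)$.

For an interval $J$ of $D$ sites, let $E_J$ be the event that $b_2$ has a $p$-crossing from $J$, but no $p^-$-crossing from within distance $2R$ of $J$. Cover $I$ by $\lceil R/D\rceil$ such intervals. Crossings of $b_2$ starting farther than $T$ from $I$ are independent of those from $I$, so
$$\lceil R/D\rceil\,\mathbb P(E_J)\ge\phi_{b_2}(R)-\phi^-_{b_2}(R+2T)-2\phi_{b_2}(R)\phi_{b_2}(3R).$$
Writing $\sigma_i=\sigma(b_i)$, we get $\mathbb P(E_J)\ge(1-o(1))D(\sigma_2-\sigma_2^-)$.

There are two disjoint ways to make $I$ fragile for $b$. In both, we choose a $p$-crossing of $b_1$ from $I$ and let $J$ be the corresponding interval from Lemma 2.3(d).

- The interval $I$ is fragile for $b_1$, and $b_2$ has a $p$-crossing from $J$.
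- There is a $p^-$-crossing of $b_1$ from $I$, and $E_J$ occurs.

In either case the two crossings are joined through the gap at parameter $p$ with conditional probability $1-o(1)$. Therefore
$$\sigma(b)-\sigma^-(b)\ge(1-o(1))\,D\,(\sigma_1\sigma_2-\sigma_1^-\sigma_2^-).$$
At parameter $p^-$, (2.2) and (2.3) give $\sigma^-(b)\le(1+o(1))D\sigma_1^-\sigma_2^-$, as in Lemma 3.1. Dividing proves the second claim. ∎

### 4.2. Proof of the upper bound

Suppose first that $\ell_{k^\circ}\le2L$. Apply Lemma 2.4 with $x=X/2$ to the cores in Proposition 3.3(c). It gives $\log\xi(p^-)\le\log\xi(p)\le KL\log L$.

Otherwise, choose checkpoints $i,k$ with $\ell_i\in[L^\theta,2L^\theta]$ and $\ell_k\in[L,2L]$. Set $z=1$ at level $i$. For a later core formed by a regular pair with a typical gap, set $z(b)=(1-o(1))(z(b_1)+z(b_2))$, with the factor from Lemma 4.1. Give all other new cores the value $0$. Then $z$ is an exact mark, $z\le2^k\le e^{2L}$, and $Y\ge\varepsilon z$ on regular cores.

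Let $\mathcal M$ be the set of level-$k$ cores with $c\ell_k\le u\le C\ell_k$ and $Z\le1$. By (2.1), the function $x=X(1+\varepsilon z)/2$ satisfies $x\le1/\phi_b^-(T)$ on $\mathcal M$. Take $U=c\ell_k$ and $V=CL$. Proposition 3.4(b) gives
$$U\,\mathbb E_k[x1_{\mathcal M}]\ge K^{-1}\varepsilon L^{2-C\theta},$$
which tends to infinity as $\varepsilon\to0$. Lemma 2.4 now gives $\log\xi(p^-)\le CL\log L$.

In both cases $\log\xi(p_c-\varepsilon)\le\varepsilon^{-1/2-\eta}$ for small $\varepsilon$. ∎

## 5. Proof of the lower bound in Theorem 1.2

### 5.1. General strategy

Now define the letters using $p=p_c-\varepsilon$, and couple with $p^+=p_c+\varepsilon$. Put
$$\kappa=\log(p^+/p),\qquad L=\ell_{k^*}.$$
By (2.5), $\xi(p)\ge T_{k^*}$, so it suffices to prove that $\kappa>L^{-2-\eta}$. If this failed, the cores in Proposition 3.3(c) would be almost as strong at $p^+$ as at $p$, and they would kill the process at $p^+$.

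Throughout this section, $\dot f$ denotes the value of $f$ at $p^+$ minus its value at $p$. Undotted quantities are evaluated at $p$.

### 5.2. The influence of one layer

Let $w_{<s}$ be the prefix of $w$ of length $s$, and let $w_{\ge s}$ be the rest.

**Lemma 5.1.** *For every word $w$,*
$$\frac1{m_p(w)}-\frac1{m_{p^+}(w)}\le\kappa\sum_{s<|w|}\frac1{m(w_{<s})\,m(w_{\ge s})}.$$

*Proof.* We adapt the resampling argument of [2, 3]. Activate each starting site and each ending site independently with probability $x$, and call a crossing *valid* if both its ends are active. This is again site percolation, with the activation included in the state of the first and last rows.

Let $\mathcal S$ be the set of sites in layer $s$ that lie on valid crossings, and fix a site $o$ in that layer. Let $E^+$, respectively $E^-$, be the event that none of the $|w|$ sites to the right, respectively left, of $o$ belongs to $\mathcal S$. We claim that $E^+$ and $E^-$ are negatively correlated given $o\in\mathcal S$.

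Let $\gamma^-$ and $\gamma^+$ be the leftmost and rightmost valid crossings through $o$. Condition on $\gamma^-$ and everything to its left. This determines $E^-$ and leaves the sites to the right with their original law.

Declaring all sites weakly to the left of $\gamma^-$ open changes neither $\gamma^+$ nor $E^+$, as one sees by taking maxima with $\gamma^-$. Therefore an increasing function of $(\gamma^+,1_{(E^+)^c})$ has a conditional mean that is increasing in $\gamma^-$. By Harris' inequality, two such functions are conditionally positively correlated. The mirror statements hold for increasing functions of $(\gamma^-,1_{E^-})$, given $\gamma^+$ and everything to its right.

Start with the pair $1_{(E^+)^c},1_{E^-}$, and repeatedly replace both functions by their conditional means, alternating between left and right and beginning with the left. Their means are preserved, and the mean of their product never increases. Both functions converge to constants, because each resampling opens all relevant sites with probability bounded below. This proves the claim.

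Now let $x\to0$. To leading order, exactly one start and one end are active. Translation invariance and Russo's formula give, up to $O(x^3)$,
$$\begin{gathered}\mathbb P(o\in\mathcal S)=x^2m(w_{<s})m(w_{\ge s}),\qquad \mathbb P(o\in\mathcal S,E^\pm)=x^2m(w),\\ \mathbb P(o\in\mathcal S,E^+,E^-)=x^2p_s\frac{\partial m(w)}{\partial p_s},\end{gathered}$$
where $p_s$ is the parameter of layer $s$. The claim therefore says that
$$-p_s\,\partial_{p_s}\frac1{m(w)}\le\frac1{m(w_{<s})m(w_{\ge s})}.$$
Sum over the bad layers and integrate from $p$ to $p^+$, using monotonicity of the right side. ∎

Let $\bar r(w)$ be the mean position of the rightmost site joined to the half-line $(-\infty,0]$. If $Q$ consists of $R$ good layers, then as $R\to\infty$,
$$m(wQ)/R\to\rho^+(w),\qquad m(Qw)/R\to\rho^-(w),\qquad m(QwQ)-2R-1\to2\bar r(w).$$
In the proof of Lemma 5.1 only bad layers contribute, so applying it to $wQ$ and $QwQ$ yields
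$$\dot\rho^+(w)\le\sum_s\frac{\kappa}{m(w_{<s})\rho^+(w_{\ge s})},\qquad \dot{\bar r}(w)\le\sum_s\frac{2\kappa}{\rho^-(w_{<s})\rho^+(w_{\ge s})}.\tag{5.1}$$
The mirror bound for $\dot\rho^-$ follows from $Qw$.

### 5.3. The influence of a gap

**Lemma 5.2.** *Let $w$ consist of at most $T_k$ i.i.d. layers, where $1\le k\le k^*+2$. Then $\mathbb E[1/\rho^\pm(w)]\le K\ell_k^{1+C\theta}$.*

*Proof.* We treat the origin as the beginning of a chunk at every level. Let $O_0$ be empty. Obtain $O_{i+1}$ from $O_i$ by reading level-$i$ letters until $2N_i$ consecutive good ones have appeared. Then $O_i=c_iH$, where $c_i$ is empty or ends with a core.

Each bad letter extends $c_i$ by a gap $Hg^jH'$ and a core. By Lemma 2.3(d) and (2.2), this multiplies $1/\rho^+$ by at most $(1+o(1))(1+X/(j+1))$. Summing over the number of bad letters gives a geometric series with ratio
$$(1+o(1))\sum_{j<2N}\mathbb E_i\Big[1+\frac X{j+1}\Big]=(1+o(1))\big(2N\pi_i+\tau\mathbb E_i[X]\big)=o(1).$$
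Proposition 3.3(b) now gives $\mathbb E[1/\rho^+(c_k)]\le K\ell_k^{1+C\theta}$.

Finally, $|O_k|\ge T_k$, and $\rho^+(O_k)\ge\rho^+(c_k)/2$ by Lemma 2.3(a). The bound for $\rho^-$ follows because $\rho^-(w)$ is at least $\rho^+$ of the reversed word. ∎

**Lemma 5.3.** *A gap at a level $k<k^*$ satisfies $\mathbb E\,\dot m(G)\le T\big(\kappa\ell_k^2L^{C\theta}+L^{-10}\big)$.*

*Proof.* Put $\Lambda=N_{k^*}^2$. Call $G$ *short* if, for every $i\le k$, its level-$i$ prefix and suffix have length at most $\Lambda T_i$. As in Lemma 2.1, their lengths divided by $T_i$ have exponential moments at most $10^{2N_i+5}$. Since $\dot m(G)\le|G|+1$, gaps that are not short contribute at most $TL^{-11}$.

By planarity, $z$ is joined to $e$ exactly when the following three conditions hold:

- $z$ starts a crossing;
- $e$ ends a crossing;
- $e$ lies between the leftmost site joined to $[z,\infty)$ and the rightmost site joined to $(-\infty,z]$.

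Hence
$$\dot m(G)\le(|G|+1)\big(\dot\rho^+(G)+\dot\rho^-(G)\big)+2\dot{\bar r}(G).\tag{5.2}$$

Let $i$ be the first level with $\ell_i\ge L^\theta$, or $i=k$ if that is smaller. By Lemma 2.3(b), $\dot\rho^+(G)\le\dot\rho^+(G_i)+L^{-20}$.

For a short gap, we have $m(G_{<s})\ge c(s+1)\rho^-(G_{<s})/\Lambda$. This follows from Lemma 2.3(c) beyond $G_0$, and from $m\ge\rho^-$ within $G_0$. Put $\omega_s=1/(\rho^-(G_{<s})\rho^+(G_{\ge s}))$. Then (5.1) gives
$$\dot\rho^+(G)\le C\kappa\Lambda\sum_{s<|G_i|}\frac{\omega_s}{s+1}+L^{-20},\qquad \dot{\bar r}(G)\le2\kappa\sum_s\omega_s,$$
and the mirror bound holds for $\dot\rho^-(G)$. Since $|G_i|\le\Lambda T_i$, the harmonic sum is at most $CL^\theta$.

So, apart from the $L^{-20}$ terms, (5.2) is bounded by a combination of the $\omega_s$ whose coefficients depend only on $|G|$ and sum to at most $C\kappa\Lambda^2TL^\theta$.

By (2.4), we may replace $G$ by $n$ i.i.d. layers, sum over $n\le\Lambda T$, and multiply by $2/T$. The two factors of $\omega_s$ are then independent. Since $\Lambda T\le T_{k^*+2}$, Lemma 5.2 gives $\mathbb E\omega_s\le\ell_k^2L^{C\theta}$. As $\Lambda=L^{o(1)}$, the lemma follows. ∎

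### 5.4. Proof of the lower bound

Suppose that $\kappa\le L^{-2-\eta}$. We use two marks.

*The first mark.* Let $\mu(b)=W(b)\max\{\rho^+(b),\rho^-(b)\}$. Start the union bound (2.3) from a single site, in either direction. This gives $\mu(b)\le\Xi\max\{\mu(b_1),\mu(b_r)\}$. So $\mu^{1/\theta}$ is a mark without source, and $\mu\le2$ at level $0$. Proposition 3.4(a) and Hölder's inequality give
$$\|\mu\|_k\le L^{C\theta}\qquad(k\le k^*).\tag{5.3}$$

*The second mark.* Call a pair of sites *changed* if it is joined at $p^+$ but not at $p$. Let $y(b)$ be the least number such that, for every $R$, a changed pair of $b$ starts in a given interval of $R$ sites with probability at most $y(b)(R+|b|)/W(b)$. At level $0$, $y\le2\kappa$.

Follow a $p^+$-crossing of $b=b_1G_1\cdots b_r$ between a changed pair. There are two cases.

- Its piece in some $b_i$ joins a changed pair. The union bound (2.3) bounds the probability of this by $\Phi(R)\big(\prod(1+y(b_i))-1\big)$.
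- Its pieces in all the $b_i$ have endpoints joined at $p$, and its piece in some $G_i$ joins a changed pair. Summing over the two ends of that piece gives the bound $\Phi(R)\mu(b_i)\mu(b_{i+1})\dot m(G_i)/T$.

Here $R\le|b|$ is the cell size from Section 3.1. Covering a general interval by such cells, we obtain
$$y(b)\le\Xi\Big(\prod_i(1+y(b_i))-1\Big)+s(b),\qquad s(b)=\Xi\sum_i\mu(b_i)\mu(b_{i+1})\frac{\dot m(G_i)}T.$$
Since $\Xi\ge1$, concavity shows that $z=\log(1+y)$ is a mark with source $s$.

*The sources.* By (3.2) and (5.3),
$$S_{k+1}\le\ell_k^{-1}L^{C\theta}\max_{j<2N}\mathbb E\Big[\frac{\dot m(G)}T(1+\Gamma)^Ke^{\Gamma/N}\Big].$$
Use $\dot m(G)/T\le1+\Gamma$, Hölder's inequality with exponents $1/(1-\theta)$ and $1/\theta$, and Lemmas 2.1 and 5.3. They give $S_{k+1}\le\ell_kL^{-2-\eta+C\theta}$.

Since $\sum_{k<k^*}1/\ell_k\le\log L$, Proposition 3.4(a) yields
$$\|z\|_{k^*}\le L^{-\eta+C\sqrt\theta}=o(1).$$

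*Conclusion.* Take $U\le KL$ from Proposition 3.3(c). The last bound gives $U\,\mathbb E_{k^*}[X;\,y\ge1]=o(1)$. Hence the cores with $U\le u\le V$, $Z\le1$ and $y<1$ form a set $\mathcal M$ with $U\,\mathbb E_{k^*}[X1_{\mathcal M}]\ge8C_0$.

At parameter $p^+$, each core in $\mathcal M$ is crossed from $T$ given consecutive sites with probability at most $4/X$. Lemma 2.4 with $x=X/4$ gives $\Theta(p^+)=0$, which contradicts $p^+>p_c$.

Thus $L>\kappa^{-1/(2+\eta)}$. For small $\varepsilon$ we have $\kappa\le3\varepsilon/p_c$, and therefore
$$\log\xi(p_c-\varepsilon)\ge\log T_{k^*}=L-\log(1/p)\ge\varepsilon^{-1/2+\eta}.\qquad∎$$

## Appendix A. Proofs of Lemmas 2.2 and 2.3

We prove the two lemmas together by induction on the level, using the standard planar gluing of crossings in opposite directions. At level $0$ good layers are fully open, and both lemmas hold with $\gamma(t)=t/2$ and $v_0=1$.

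### A.1. Lemma 2.2 up to level $k$ implies Lemma 2.3 at level $k$

Except with probability $2\beta_i$, the word $G_i$ has crossings $P_i^\pm$ within $d_i$ of $z\pm(\gamma_i-d_i)$. The path $P_i^+$ starts weakly to the left of $z$ and never goes below $z-2d_i$. For $i<k$, it ends beyond $z+T_{i+1}/4$. The mirror statements hold for $P_i^-$.

(a) At level $0$, use the two diagonals from $z$. Suppose that $Q$ is a crossing of $G_{i-1}$ from $z$ within $T_{i-1}/50$ of $z-\gamma_{i-1}$. Then $P_i^+$ starts weakly to the left of $Q$ and is to its right at the end of $G_{i-1}$, so they meet.

Follow $Q$ until the first meeting, and then follow $P_i^+$. Before the meeting, $P_i^+\le Q\le z+T_{i-1}/50$. So the resulting path stays within $T_i/50$ of $z+\gamma_i$. The other sign is symmetric, and $\sum_i\beta_i=o(1)$.

(b) Suppose that $i<k$ and that $z$ starts a crossing of $G_i$, say one ending weakly to the left of $z$. It meets $P_i^+$, so $z$ is joined to the end of $P_i^+$. That crossing meets $P_{i+1}^-$, and we continue alternately up to level $k$.

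(c) We have $\gamma_i(|w|)\ge T_i/3$. By (a), with probability $1-o(1)$ the site $z$ starts crossings of $w$ ending beyond $z\pm T_i/4$. On this event, every site between the two endpoints that ends a crossing is joined to $z$. Harris' inequality gives the claim.

(d) For $k\ge1$, a gap contains $j+2$ whole consecutive letters. By (a), with probability $1-o(1)$ the site $z$ starts two crossings whose endpoints enclose a fixed interval of $D$ sites. By the time-reversed form of (a), a given site of that interval ends a crossing with probability $1-o(1)$. It is then joined to $z$.

### A.2. Both lemmas at level $k$ imply Lemma 2.2 at level $k+1$

Take a string of at most $n_{k+1}$ good level-$(k+1)$ letters. By prepending one letter, we may assume that it begins with $g^N$. Put $B=N^{1/4}T$.

*Legs.* Cut the string at each core absorbed at this step. Also insert empty cuts that split each run of more than $n_k/2$ good level-$k$ letters into pieces of between $n_k/5$ and $n_k/2$ letters. Call the words between cuts *legs*.

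Each leg is a factor of a string of at most $n_k$ good letters, so it has a curve. Each leg contains at least $N$ whole letters, and at least $2N$ if it lies between two cuts.

*Connectors.* Around a cut $b$, consider the word $G_-bG_+$ that extends $N$ whole good letters to each side. We claim that it has a nonincreasing curve with two properties:

- it is constant on $b$ and drops by at least $NT/4$ on each of $G_\pm$;
- each translate is followed within distance $B$ by some crossing, except with probability $\beta_k$.

For an empty cut, reflect Lemma 2.2. For an absorbed core, an interval of $\lceil W(b)\rceil$ sites starts a crossing of $b$ with probability at least $1-1/e$. Extend that crossing through $G_-$ and $G_+$ using Lemma 2.3(a). Since $|b|\le W(b)\le N^{1/10}T$, a tube of half-width $2N^{1/10}T$ around the resulting curve contains a crossing with probability at least $1/2$. At least $N^{1/10}$ disjoint translates of this tube fit within distance $B$, which proves the claim.

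*Gluing.* Form $\tilde\gamma$ by concatenating the curves of the legs, dropping by $4B$ at each cut, and taking the middle value inside a core. Center each connector at that middle value. There are at most $Cn_{k+1}$ legs and cuts, so with probability at least $1/2$ all the corresponding crossings exist.

The incoming path is to the left of the connector at the start of $G_-$, and to its right at the cut. Hence they meet in $G_-$. Similarly, the connector meets the outgoing path in $G_+$. Because the curves are monotone, the piece of the connector between these meetings stays within $6B$ of $\tilde\gamma$.

Let $\gamma$ be the running maximum of $\tilde\gamma$. Each leg gains more than $4B$, so $\gamma-\tilde\gamma\le4B$. The glued crossing thus stays within $10B$ of $\gamma$. At least $N^{1/2}$ disjoint translates of this tube fit within distance $d_{k+1}$, which gives part (b).

*Advance.* Consider $j$ consecutive level-$(k+1)$ letters that contain $a$ absorbed cores. They contain at least $(j+a)N$ good level-$k$ letters and at most $1+15jN/n_k$ empty cuts. Each leg or cut costs at most $5B$, and the $N$ extra letters at each core more than pay for that core.

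This gives the first assertion of (a), with
$$v_{k+1}=v_k-CN_k^{1/4}/n_k.$$
These losses sum to $o(1)$. Finally, over any $N$ consecutive good level-$k$ letters, $\gamma$ gains at least $v_kNT/2-CB\ge T_{k+1}/3$. ∎
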